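\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Af}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\len}{len}

\title{Homology of spaces of rational curves on del Pezzo surfaces}
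\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the homological Cohen--Jones--Segal conjecture for complex del Pezzo surfaces of every degree. For an ample class $\alpha$, the pointed rational curves of class $k\alpha$ have the integral homology of a component of the double loop space, in a range of degrees tending to infinity with $k$. The only exception is the anticanonical ray on surfaces of degree $1$ and $2$, where the statement already fails for $H_0$. The proof rests on a homological version of bend-and-break, derived from Artin's vanishing theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective complex variety with a base point. A pointed rational curve on $X$ is in particular a point of the double loop space of $X$. How much of the homology of the double loop space is accounted for by rational curves of large degree?

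For $\alpha\in H_2(X,\ZZ)$, write $\Alg_{\alpha,*}(\PP^1,X)\subseteq\Top_{\alpha,*}(\PP^1,X)$ for the spaces of pointed algebraic and continuous maps of class $\alpha$. For projective space, Segal \cite{Segal} proved that this inclusion becomes highly connected as the degree grows. The conjecture that grew out of the work of Cohen, Jones and Segal \cite{CJS} predicts the same behaviour for Fano varieties. We use its homological form, as in \cite{DT,DLTT}: for $\alpha$ in the interior of the cone of nef curves and any $i$, the map
\begin{equation}\label{eq:CJS}
H_i(\Alg_{k\alpha,*}(\PP^1,X),\ZZ)\longrightarrow H_i(\Top_{k\alpha,*}(\PP^1,X),\ZZ)
\end{equation}
should be an isomorphism for all $k\gg0$.

In this paper $X$ is a del Pezzo surface, with canonical class $K$ and degree $K^2$. In degree at least $6$ the surface is toric, and the conjecture goes back to Segal and Guest \cite{Guest}. Das and Tosteson \cite{DT} proved it in degree $5$, and Das, Lehmann, Tanimoto and Tosteson \cite{DLTT} in degree $4$, in both cases for $\alpha$ in a dense open subcone of the ample cone. In lower degree, \cite{DT} covers a subcone which is not dense. We treat all degrees, down to $2$ and $1$, and all ample classes.

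To state the result we need to measure how positive a class is. Let $\mathcal E$ be the finite set of primitive generators of the extremal rays of the effective cone. When $K^2\le7$ these are the $(-1)$-curves. Let $\|\alpha\|_\perp=((K\cdot\alpha)^2/K^2-\alpha^2)^{1/2}$ be the length of the projection of $\alpha$ to the negative definite space $K^\perp$. Put
\[
\delta(\alpha)=\begin{cases}\min_{E\in\mathcal E}\alpha\cdot E&\text{if }K^2\ge3,\\[2pt]
\min\bigl(\min_{E\in\mathcal E}\alpha\cdot E,\ \|\alpha\|_\perp\bigr)&\text{if }K^2\le2.\end{cases}
\]

\begin{thm}\label{thm:main}
Let $X$ be a smooth complex del Pezzo surface, with a base point lying on no $(-1)$-curve. For every $q$ there is a constant $\Delta$ such that
\[
H_i(\Alg_{\alpha,*}(\PP^1,X),\ZZ)\longrightarrow H_i(\Top_{\alpha,*}(\PP^1,X),\ZZ)
\]
is an isomorphism whenever $i\le q$ and $\delta(\alpha)\ge\Delta$.
\end{thm}

The extra term in degrees $1$ and $2$ cannot be dropped. On the anticanonical ray, multiple covers of curves of anticanonical degree two are known to give extra components of the space of rational curves \cite{Testa,BLRT}. Theorem~\ref{thm:main} shows that no other ample ray is exceptional, in any homological degree.

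\begin{cor}\label{cor:main}
Let $X$ be a smooth complex del Pezzo surface with a very general base point, and let $\alpha$ be an ample class. The following are equivalent.
\begin{enumerate}
\item For every $i$, the map \eqref{eq:CJS} is an isomorphism for all $k\gg0$.
\item Either $K^2\ge3$, or $\alpha$ is not proportional to $K$.
\end{enumerate}
\end{cor}

All components of the double loop space are homotopy equivalent, so Theorem~\ref{thm:main} is also a homological stability theorem. For example, the first homology of $\Alg_{\alpha,*}(\PP^1,X)$ stabilizes to $\pi_3(X)$, which is $\ZZ^{35}$ in degree $2$ and $\ZZ^{44}$ in degree $1$.

\subsection{Del Pezzo surfaces and Manin's conjecture}
Following Batyrev and Ellenberg--Venkatesh, homological stability for spaces of curves is regarded as the topological counterpart of Manin's conjecture over $\mathbb F_q(t)$; see \cite{DLTT,Tanimoto}. The group $H_0$ governs the order of growth of the number of rational points, and the higher homology governs Peyre's constant. In this dictionary, the exception in Corollary~\ref{cor:main} reflects the thin set that has to be discarded before counting.

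Our constant $\Delta$ is not effective. On their subcones, the theorems of \cite{DT,DLTT} give a linear stable range, which we do not recover. In particular we make no claim about point counts.

\subsection{Proof strategy}
Write $X$ as the blowup of $\PP^2=\PP(V)$ at points $p_i=[\ell_i]$, and let $H$ be the class of a line. As in \cite{DT}, we enlarge the space of maps to a space $M_\alpha$ of pairs $(w,x)$. Here $w=(w_i)$ is a tuple of disjoint divisors on $\PP^1$, and $x$ is a $V$-valued polynomial taking values in $\ell_i$ along $w_i$. When the degree of $x$ is large compared with that of $w$, this is essentially a vector bundle over a configuration space. For surfaces of low degree, however, $M_\alpha$ can have much smaller dimension than the configuration space. We therefore do not try to describe its fibres. We show instead that multiplying $x$ by a linear form gives a map $M_\alpha\to M_{\alpha+H}$ that is highly connected on homology. Repeating this moves $\alpha$ into the range treated in \cite{DT}.

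Let $P_q(\alpha)$ be the $q$th relative homology group of this map. We prove that it vanishes by induction on $q$, allowing finitely many jets of $x$ to be prescribed. The inductive step has three parts.
\begin{itemize}
\item \emph{Bending.} Every class in $P_q(\alpha)$ comes from curves sending $0$ and $\infty$ to two very general points.
\item \emph{Breaking.} Each divisor class $D$ defines a unit $s_D$ on the space of such curves. If $D\cdot\alpha$ is large, a Lefschetz theorem pushes homology classes into the region where $s_D$ tends to zero. There the curves acquire a bubble at $0$. By induction only the generic bubbles matter. These are free curves, of a class $\beta$ with $-K\cdot\beta\le3$ and $D\cdot\beta>0$.
\item \emph{Merging.} We repeat this with suitably chosen classes $D$ and smooth the resulting chain of bubbles. By Testa's irreducibility theorem, the smoothed bubble degenerates to a curve with a line attached. Attaching a line is homotopic to the map $M_{\alpha-H}\to M_\alpha$, so it kills relative homology.
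\end{itemize}
A stratification argument then leads from $M_\alpha$ back to the space of maps.

\subsection{Summary of paper}
Section~\ref{sec:sheaves} collects the sheaf theory that we need. Section~\ref{sec:sections} introduces the spaces $M_\alpha(\tau)$ and describes their closures away from subsets of large codimension. The Lefschetz theorem is proved in Section~\ref{sec:lefschetz}, and the gluing maps are constructed in Section~\ref{sec:gluing}. Section~\ref{sec:stability} contains the induction. In Section~\ref{sec:compare} we compare with continuous maps and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\subsection{Relation to other work}
The incidence model $(w,x)$ is taken from \cite{DT}. We also use the main theorem of \cite{DT}, and through it the work of Boyer, Hurtubise and Milgram \cite{BHM}, to identify the stable homology. The bar complexes of \cite{DT,DLTT} are not otherwise used. Homological stability with prescribed jets was studied by Tanimoto and Tschinkel \cite{TT} for conic and quadric surface bundles. Here jets are forced on us by the induction.

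Our other main input is the irreducibility theorem of Testa \cite{Testa}, completed in degree $1$ by Beheshti, Lehmann, Riedl and Tanimoto \cite{BLRT}. Deducing higher stability from information about components is in the spirit of Ellenberg, Venkatesh and Westerland \cite{EVW}.

Several ingredients are variants of known ideas. Breaking curves at marked points is Mori's method; see \cite{JLR} for a recent sharp form. Lemma~\ref{lem:cone} is a standard local Lefschetz theorem; compare \cite{GM}. Lemma~\ref{lem:nonfree} is an elementary instance, for surfaces, of a principle of Lehmann, Riedl and Tanimoto \cite{LRT}: non-free curves either have large codimension or come from accumulating maps. The local models of \S\ref{sec:local} play the role of Drinfeld's finite-dimensional models of arc spaces \cite{Drinfeld}. For a different approach to stability, for hypersurfaces of low degree, see Browning and Sawin \cite{BS}.

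\subsection{Further questions}
\subsubsection{The anticanonical ray} Suppose $K^2\le2$ and $\alpha=-K$. Does \eqref{eq:CJS} become an isomorphism for $k\gg0$ once the components of multiple covers are removed? Our argument does not apply, because Lemma~\ref{lem:nonfree}(2) fails on this ray.

\subsubsection{The stable range} Can $\Delta$ be taken linear in $q$? Such a bound, with a proof valid in positive characteristic, is what the method of \cite{DLTT} would need in order to count points.

\section{Constructible sheaves and nearby cycles}\label{sec:sheaves}

Varieties carry the analytic topology, and dimensions are complex. Until \S\ref{sec:final}, homology and sheaves have coefficients in a field $\Lambda$. None of our constants depends on $\Lambda$. A map is \emph{homology $q$-connected} if its relative homology vanishes in degrees $\le q$.

\subsection{Perverse degrees}
Write $\pD^{\ge e}$ for the constructible complexes in perverse degrees $\ge e$, normalized so that the constant sheaf on a manifold of dimension $e$ lies in $\pD^{\ge e}$. We use the following standard facts. For the first three see \cite[\S2.2 and \S4.1]{BBD}.
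\begin{enumerate}
\item[(F1)] If $i$ is a locally closed immersion, then $Ri_*$ and $i^!$ preserve $\pD^{\ge e}$. Restriction to the zero locus of a function takes $\pD^{\ge e}$ to $\pD^{\ge e-1}$.
\item[(F2)] An object of $\pD^{\ge e}$ supported in dimension $\le e'$ has no cohomology sheaves in degrees $<e-e'$. Hence the hypercohomology in degrees $\le q$ of an object of $\pD^{\ge e}$ is unchanged by removing a closed subvariety of dimension $\le e-q-2$.
\item[(F3)] (Artin vanishing.) On an affine variety, an object of $\pD^{\ge e}$ has $H^i_c=0$ for $i<e$.
\item[(F4)] Let $Y\to Y'$ be a morphism of varieties that are smooth over a smooth variety $T$. If it is homology $q$-connected on each fibre, then it is homology $q$-connected.
\end{enumerate}
Fact (F4) follows from Poincar\'e duality and the Leray spectral sequence with compact supports.

\subsection{The locus where a unit tends to zero}
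Let $A$ be a smooth variety, let $Y\subseteq A$ be a smooth locally closed subvariety of pure dimension $e$, and let $s:Y\to\CC^*$ be a regular function.

\begin{defn}
Let $\gamma:Y\to A\times\Af^1$ be the graph of $s$. We write $\Psi_s(Y)$ for the restriction of $R\gamma_*\Lambda$ to $A=A\times\{0\}$.
\end{defn}

The stalk of $\Psi_s(Y)$ at $a$ is the colimit of the groups $H^*(Y\cap O\cap\{|s|<\epsilon\})$, over neighbourhoods $O$ of $a$ and $\epsilon>0$. There is a canonical map $H^*(Y)\to H^*(A,\Psi_s(Y))$. The complex $\Psi_s(Y)$ lies in nonnegative degrees and in $\pD^{\ge e-1}$, and its support has pure dimension $e-1$. It is unchanged when $s$ is multiplied by a unit on $A$, and its formation commutes with smooth pullback. For $j':Y'\hookrightarrow A'$, the K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
\Psi_s(Y\times Y')=\Psi_s(Y)\boxtimes Rj'_*\Lambda .
\end{equation}

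\begin{lem}\label{lem:cone}
Suppose that $A$ is a vector space on which $\CC^*$ acts with positive weights, that $Y$ is invariant, and that $s$ is homogeneous of positive weight. Then $H^i(Y)\to H^i(A-0,\Psi_s(Y))$ is an isomorphism for $i\le e-3$.
\end{lem}
\begin{proof}
The complex $R\gamma_*\Lambda$ descends to the sphere $((A\times\Af^1)-0)/\mathbb R_{>0}$. The map in question is restriction from this sphere to the closed subset $(A-0)/\mathbb R_{>0}$, whose complement is $O=(A\times\CC^*)/\mathbb R_{>0}$. By (F3), $H^i_c(A\times\CC^*,R\gamma_*\Lambda)=0$ for $i<e$. Since $A\times\CC^*\cong O\times\mathbb R$, the compactly supported cohomology of $O$ vanishes in degrees $<e-1$. The sphere is compact, so the lemma follows.
\end{proof}

The next lemma will stop marked points from colliding.

\begin{lem}\label{lem:pole}
Let $\lambda$ be a regular function on $A$ with no zeros on $Y$, and let $i$ be the inclusion of $\{\lambda=0\}$. There is $k_0$ such that $i^!\Psi_{s/\lambda^k}(Y)=0$ for all $k\ge k_0$. If $(A,Y,s,\lambda)$ varies in an algebraic family of finite type, then $k_0$ can be chosen uniformly.
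\end{lem}
\begin{proof}
Choose a resolution $\tilde Y$ of the closure of $Y$, containing $Y$ as the complement of a simple normal crossings divisor. Write $j:Y\to\tilde Y$ for the inclusion. Choose $k_0$ so that for $k\ge k_0$ the function $s'=s/\lambda^k$ has a pole along every component of $\{\lambda=0\}$ in $\tilde Y$. By proper base change it suffices to prove the assertion with $\tilde Y$ in place of $A$.

Let $Z$ be the union of the boundary components along which $s'$ vanishes. Away from $Z$ the function $|s'|$ is locally bounded below, so $\Psi_{s'}(Y)$ is supported on $Z$. Near a point of $Z$, choose coordinates in which the boundary is a union of coordinate hyperplanes and $s'$ is a monomial. In a small polydisc $O$, the condition $|s'|<\epsilon$ is a nonempty convex condition on the logarithms of the absolute values of the boundary coordinates. So $Y\cap O\cap\{|s'|<\epsilon\}\to Y\cap O$ is a homotopy equivalence, and $\Psi_{s'}(Y)=(Rj_*\Lambda)|_Z$.

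The divisors $Z$ and $\{\lambda=0\}$ have no common component. Locally, therefore, $(Rj_*\Lambda)|_Z$ is an external product in which each coordinate dividing $\lambda$ contributes the derived pushforward of $\Lambda$ from a punctured disc. Such a complex is killed by $i^!$.

In a family over an irreducible base, a resolution of the total space restricts to resolutions of the fibres, with the same multiplicities, over a dense open subset of the base. Uniformity follows by Noetherian induction.
\end{proof}

\section{Section spaces and unobstructedness}\label{sec:sections}

Theorem~\ref{thm:main} for $\PP^2$ and $\PP^1\times\PP^1$ follows from \cite{Segal}. So from now on $V=\CC^3$, and $\pi:X\to\PP(V)$ is the blowup of points $p_i=[\ell_i]$ for $1\le i\le r$, where $1\le r\le8$. Let $E_i$ be the exceptional curves. We write $\alpha=(d;n)$ for the class $dH-\sum n_iE_i$, and we call $|\alpha|=-K\cdot\alpha$ its \emph{degree}. Rational curves of degree $2$ and $3$ are called \emph{conics} and \emph{cubics}.

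There are finitely many rational curves of degree $1$: the $(-1)$-curves and, if $K^2=1$, the singular members of $|-K|$. Let $\Xi$ be their union. We identify points of $X-\Xi$ with their images in $\PP(V)$.

In the phrase ``for $\delta(\alpha)\gg0$'', the threshold may depend on $\pi$ and on the integers and divisor classes fixed in the statement, but on nothing else. A bounded change in $\alpha$ changes $\delta(\alpha)$ by a bounded amount.

\subsection{Free curves}
A map $f:\PP^1\to X$ is \emph{$N$-free} if $H^1(f^*T_X(-N))=0$. Thus $1$-free means free. We use the following theorem.

\begin{thm}[{\cite{Testa}, \cite[Theorem 1.6]{BLRT}}]\label{thm:testa}
Let $\beta$ be an ample class with $|\beta|\ge3$. The space of free maps of class $\beta$ that are birational onto their image is nonempty and irreducible.
\end{thm}

Suppose that the class $\gamma$ of a conic is ample. Then $\gamma^2$ is even and positive, and $K^2\gamma^2\le4$ by the Hodge index theorem. If $K^2=1$ and $\gamma^2=2$, then $\gamma+K$ is a $(-1)$-class orthogonal to $\gamma$, which is impossible. So equality holds, and
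\begin{equation}\label{eq:conic}
\text{an ample conic class is proportional to $K$, and occurs only if $K^2\le2$.}
\end{equation}
Multiple covers of free curves of degree $\ge3$ form families of less than the expected dimension. Hence, in Theorem~\ref{thm:testa}, the space of \emph{all} free maps of class $\beta$ is irreducible, provided that $K^2\ge3$ or $\beta$ is not proportional to $K$.

\begin{lem}\label{lem:nonfree}
\begin{enumerate}
\item For every class $\alpha$, the maps of class $\alpha$ whose image is not contained in $\Xi$ form a variety of dimension at most $|\alpha|+2$.
\item Fix $N$ and $e$. For $\delta(\alpha)\gg0$, the maps of class $\alpha$ that are not $N$-free form a variety of dimension at most $|\alpha|-e$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $F$ be an irreducible family of maps of class $\alpha$ which are not $N$-free and whose images are not contained in $\Xi$. Suppose that $\dim F\ge2N+2$. We claim that
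\begin{equation}\label{eq:split}
\alpha=m\gamma+\beta,\qquad 2m\ge\dim F-2N-1,
\end{equation}
where $\beta$ is effective and $\gamma$ is the class of a rational curve with $|\gamma|\ge2$.

Fixing the values of the maps at $N$ points gives an irreducible subfamily $F'$ of dimension at least $\dim F-2N\ge2$. Its tangent space at $f$ lies in $H^0(f^*T_X(-N))$. The bundle $f^*T_X(-N)$ has a negative summand, so its sections generate a subsheaf of rank at most one. Hence the graphs of the maps in $F'$ sweep out a surface in $\PP^1\times X$. Let $Y\to\PP^1$ be a resolution of this surface, with general fibre $R$.

The general graphs lift to sections $\sigma$ of $Y\to\PP^1$. They form a family of rational curves of dimension at least two, so $Y$ is rational and they are linearly equivalent. Thus $h^0(\sigma)\ge\dim F'+1$. They cut out a moving linear system of degree one on $R$, so $R\cong\PP^1$. Each subtraction of $R$ from $\sigma$ therefore lowers $h^0$ by at most $2$, and $\sigma-mR$ is effective for $m=\lfloor\dim F'/2\rfloor$. Push forward to $X$, and let $\gamma$ be the class of the image of $R$. If $|\gamma|=1$, then $Y$ maps into $\Xi$, contrary to assumption. This proves \eqref{eq:split}.

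For (1), the space of $0$-free maps has dimension $|\alpha|+2$, and \eqref{eq:split} with $N=0$ bounds the dimension of the rest by $|\alpha|+1$.

For (2), no map has image in $\Xi$ once $\delta(\alpha)>0$. Suppose that $\dim F>|\alpha|-e$ and that $|\alpha|$ is large. Then \eqref{eq:split} forces $|\gamma|=2$ and $|\beta|\le e+2N$, so $\beta$ lies in a finite set. The class $\gamma$ is nef by adjunction. Either it is orthogonal to some $E\in\mathcal E$, or it is ample and \eqref{eq:conic} applies. In both cases $\delta(m\gamma+\beta)$ is bounded independently of $m$.
\end{proof}

\subsection{Sections and their defects}
For $\alpha=(d;n)$ put
\[
A_\alpha=\prod_i\Sym^{n_i}(\PP^1)\times\PP\bigl(H^0(\cO(d)\otimes V)\bigr).
\]

\begin{defn}
A \emph{section} of class $\alpha$ is a point $\xi=(w,x)\in A_\alpha$ such that $x|_{w_i}$ takes values in $\ell_i$ for every $i$, and the image of $[x]$ is not contained in $\pi(\Xi)$. It is \emph{separated} if the $w_i$ are pairwise disjoint. A \emph{limit section} is a section lying in the closure of the separated ones.
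\end{defn}

The rational map $[x]$ lifts to a morphism $f=f_\xi:\PP^1\to X$. For $a\in\PP^1$, let $b_a$ be the order of vanishing of $x$ at $a$. Let $\nu_{a,i}$ and $\mu_{a,i}$ be the multiplicities of $w_i$ and $f^*E_i$ at $a$. The \emph{type} and the \emph{defect} of $\xi$ at $a$ are the classes
\[
\theta_a=(b_a;\nu_a),\qquad\beta_a=(b_a;\nu_a-\mu_a).
\]
We have $\nu_{a,i}\le b_a+\mu_{a,i}$ and $\alpha=f_*[\PP^1]+\sum_a\beta_a$. A section is determined by $f$ and its defects. The sections without defects are exactly the maps of class $\alpha$ whose image is not contained in $\Xi$.

\begin{lem}\label{lem:bubble}
Let $\xi$ be a limit section with $\beta_a\ne0$. Then $\beta_a$ is represented by a connected effective cycle $R_a$ which has rational components and passes through $f(a)$. If $\xi$ is a limit of separated sections $\xi_n$ with $f_{\xi_n}(a)=y$, then $R_a$ can be chosen to pass through $y$ as well.
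\end{lem}
\begin{proof}
First let $\xi$ be separated. Choose a line $L$ whose strict transform contains $f(a)$, and which passes through $p_i$ if $a\in w_i$. This is possible unless $a\in w_i$ and $f(a)\in E_j$ with $j\neq i$; in that case take the line $p_ip_j$. Then $R_a=b_a\pi^*L+\sum_i(\mu_{a,i}-\nu_{a,i})E_i$ has the required properties. So the graph of $f$ together with the curves $\{a\}\times R_a$ is a connected cycle in $\PP^1\times X$, whose class depends only on $\alpha$.

In general, pass to a convergent subsequence of these cycles. The limit is connected and has rational components. It consists of the graph of $f$ and of vertical curves. Over a small disc around $a$, the intersection numbers of the cycles with a general line and with $E_i$ are preserved in the limit. For the approximating cycles they count the zeros of a linear form in $x$ and the points of $w_i$ in the disc. It follows that the vertical part over $a$ has class $\beta_a$. It contains $f(a)$ by connectedness. In the last situation the limit cycle contains $(a,y)$, so its vertical part does too.
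\end{proof}

\begin{defn}
A limit section is \emph{$(B,N)$-tame} if $f$ is $N$-free, $\sum_a|\beta_a|\le B$, and all the numbers $b_a,\nu_{a,i},\mu_{a,i}$ are at most $B$.
\end{defn}

\begin{prop}\label{prop:tame}
For every $e$ there is $B$ with the following property. For every $N$ and for $\delta(\alpha)\gg0$, the limit sections of class $\alpha$ that are not $(B,N)$-tame form a set of dimension at most $|\alpha|-e$.
\end{prop}
\begin{proof}
Consider limit sections with $\sum|\beta_a|=t$. By Lemma~\ref{lem:nonfree}(1), the map $f$ depends on at most $|\alpha|-t+2$ parameters. By Lemma~\ref{lem:bubble}, defects of degree one lie in the finite set $f^{-1}(\Xi)$. There are at most $t/2$ other defects. So these sections form a set of dimension at most $|\alpha|+2-t/2$, and we may assume $t\le2e+4$.

The $\beta_a$ now range over a finite set, so the $b_a$ are bounded. By Lemma~\ref{lem:nonfree}(2) we may assume that $f$ is $\max(N,e+3)$-free. Among such maps, those having contact of order $\ge e+3$ with some $E_i$ at some point have codimension at least $e+2$. Discarding them bounds the $\mu_{a,i}$, and hence the $\nu_{a,i}=\mu_{a,i}+\beta_a\cdot E_i$.
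\end{proof}

In each application we first take $e$ large in terms of the homological degree and the length of the jet conditions. This determines $B$, and we then take $N$ large in terms of all of these. With this understood, we simply say \emph{tame}.

\subsection{Jet conditions}
A \emph{jet condition} $\tau$ is a morphism from a finite subscheme $g\subset\PP^1$ to $\PP(V)$. Its support and its length $\len\tau$ are those of $g$. We write $\tau\cup\tau'$ for the union of conditions with disjoint supports.

\begin{defn}
Let $S_\alpha(\tau)$ be the scheme of separated sections such that $w$ avoids $g$, the section $x$ has no zero on $g$, and $[x]|_g=\tau$. It is locally cut out in $A_\alpha$ by $2\sum n_i+2\len\tau$ equations. Let $M_\alpha(\tau)\subseteq S_\alpha(\tau)$ be the open subset where their differentials are independent. It is smooth of dimension $|\alpha|+2-2\len\tau$.
\end{defn}

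For $c\notin\supp\tau$, let $\sigma_c:S_\alpha(\tau)\to S_{\alpha+H}(\tau)$ be the embedding that multiplies $x$ by a linear form vanishing at $c$. These maps commute with one another and depend continuously on $c$.

\begin{lem}\label{lem:transverse}
\begin{enumerate}
\item The map $\sigma_c$ takes $M_\alpha(\tau)$ into $M_{\alpha+H}(\tau)$.
\item If $\xi\in S_\alpha(\tau)$ has no defects outside $\supp\tau$ and $f$ is $(\len\tau)$-free, then $\xi\in M_\alpha(\tau)$.
\end{enumerate}
\end{lem}
\begin{proof}
The differential of the equations takes values in the sections of the torsion sheaf
\[
\mathcal N=\bigoplus_i(V/\ell_i)\otimes\cO_{w_i}\ \oplus\ (V\otimes\cO_g)/\cO_gx .
\]
For (1), multiplying variations of $\xi$ by the linear form realizes all sections of $\mathfrak m_c\mathcal N$. Varying the value of $x$ at $c$ realizes the quotient $\mathcal N/\mathfrak m_c\mathcal N$.

For (2), put $\mathcal G=(\pi f)^*T_{\PP(V)}$. The variations of $[x]$ form the space $H^0(\mathcal G)$, and $\mathcal N=\mathcal G|_{g+\sum w_i}$. In blowup coordinates $(u,v)\mapsto(u,uv)$, the image of $T_X$ modulo $u$ is spanned by $(1,v)$. So the variations of $w_i$ realize exactly the image of $f^*T_X$ in $\mathcal G|_{w_i}$. What remains of $\mathcal N$ is a quotient of $\mathcal G/f^*T_X(-g)$. The space $H^0(\mathcal G)$ surjects onto it, because $H^1(f^*T_X(-g))=0$.
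\end{proof}

\subsection{Local models}\label{sec:local}
Let $a\in\PP^1$, and choose an affine coordinate centred at $a$. For $\nu\in\mathbb N^r$ and $k\ge1$, consider the pairs $(w,\bar x)$ with
\[
w\in\prod_i\Sym^{\nu_i}(\Af^1),\qquad\bar x\in V\otimes\cO_h,\qquad h=k\cdot a+\sum_iw_i .
\]
They form a smooth variety. Let $\fA_{\nu,k}$ be its quotient stack by the smooth group scheme $\cO_h^\times$, which acts by scaling $\bar x$. Sheaves on $\fA_{\nu,k}$ are equivariant sheaves on this variety.

Let $\xi=(w,x)\in A_\alpha$, and let $\Sigma\subset\PP^1$ be finite. The \emph{reduction} of $\xi$ along $\Sigma$ is the point $\xi'=(w',x')$ obtained by deleting the points of $\Sigma$ from $w$ and dividing $x$ by its zeros in $\Sigma$. It has class $\alpha'=\alpha-\sum_{a\in\Sigma}\theta_a$. In a neighbourhood of $\xi$ the divisors split uniquely as $w'+\sum_aw^a$, with $w^a$ close to $a$. Recording $w^a$ and the restriction of $x$ gives a map from this neighbourhood to $\prod_{a\in\Sigma}\fA_{\nu_a,k_a}$, for any choice of the $k_a$.

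\begin{prop}\label{prop:local}
Let $\tau_0$ be a jet condition supported away from $\Sigma$. Let $j$ consist of the jets of $[x']$ of length $\max(1,k_a+\sum_i\nu_{a,i}-b_a)$ at the points $a\in\Sigma$. Suppose that $\xi'\in M_{\alpha'}(\tau_0\cup j)$. Then the equations along $w'$ and those of $\tau_0$ cut out a smooth germ $Q\subseteq A_\alpha$ at $\xi$, and the map
\[
Q\longrightarrow\prod_{a\in\Sigma}\fA_{\nu_a,k_a}
\]
is smooth.
\end{prop}
\begin{proof}
The divisors $w^a$ vary freely in $A_\alpha$, so we may keep them fixed. Write $h$ for the sum of the divisors $h$ attached to the points of $\Sigma$. We must show that the variations of $(w',x)$ surject onto the sum of $(V\otimes\cO_h)/\cO_hx$ and the target of the equations of $Q$. Write $x=\psi x'$. By hypothesis, the variations of $\xi'$, multiplied by $\psi$, realize the submodule of multiples of $\psi$. The quotient by this submodule is a quotient of $V\otimes\cO/\psi$. The variations of $x$ surject onto it, since $\deg\psi\le d$.
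\end{proof}

By Lemma~\ref{lem:transverse}(2), the hypothesis holds when $\xi$ is a tame limit section satisfying $\tau_0$, the set $\Sigma$ contains its defects, and $\#\Sigma$, $\len\tau_0$ and the $k_a$ are bounded.

Given a jet condition $\tau$, let $\fY_a\subseteq\fA_{\nu_a,k_a}$ be the locus of \emph{local solutions}. Here the $w_i$ are disjoint and $\bar x|_{w_i}$ takes values in $\ell_i$. If $a\in\supp\tau$, we take $k_a\ge\len\tau$ and also require that $w$ avoid $a$, that $\bar x(a)\ne0$, and that $[\bar x]$ have the prescribed jet. For fixed $w$ these are independent linear equations in $\bar x$, together with an open condition. So, if $\tau_0$ is the part of $\tau$ away from $\Sigma$, then in the situation of Proposition~\ref{prop:local}
\begin{equation}\label{eq:preimage}
\text{near $\xi$, the space $M_\alpha(\tau)$ is the preimage in $Q$ of }\textstyle\prod_{a\in\Sigma}\fY_a .
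\end{equation}
In particular, every tame point of $S_\alpha(\tau)$ lies in $M_\alpha(\tau)$.

\section{A Lefschetz theorem for section spaces}\label{sec:lefschetz}

Fix a coordinate $z$ on $\PP^1$. Call a jet condition \emph{anchored} if it has the form $\tau=\tau_1\cup(\infty\mapsto y_\infty)$, where $\tau_1$ is supported in $\CC^*$ and $y_\infty\notin\Xi$. For $y\notin\Xi$ we abbreviate $M_\alpha(\tau\cup(0\mapsto y))$ to $M_\alpha(\tau,y)$.

Let $\tau$ be anchored, and choose vectors $v$ and $v_\infty$ representing $y$ and $y_\infty$. We normalize $x$ to have leading term $v_\infty z^d$, and we let $\phi_i$ be the monic polynomial defining $w_i$. The remaining coefficients of $x$ and of the $\phi_i$ are coordinates on an affine space $\Af_\alpha$ containing $M_\alpha(\tau,y)$. Every point of the closure of $M_\alpha(\tau,y)$ in $\Af_\alpha$ is a limit section, because $y_\infty\notin\Xi$. A divisor class $D=u_0H+\sum u_iE_i$ defines a unit on $M_\alpha(\tau,y)$:
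\[
s_D=\bigl(x(0)/v\bigr)^{u_0}\prod_i\phi_i(0)^{u_i}.
\]

\begin{thm}\label{thm:lefschetz}
Fix $q$, $m$ and $D$. Let $\tau$ be anchored of length $\le m$, let $y\notin\Xi$, and put $Y=M_\alpha(\tau,y)$. For $\delta(\alpha)\gg0$ and $D\cdot\alpha\gg0$, the map
\[
H^i(Y)\longrightarrow H^i(\Af_\alpha,\Psi_{s_D}(Y))
\]
is an isomorphism for $i\le q$.
\end{thm}
\begin{proof}
Let $\lambda\in\CC^*$ act on $\Af_\alpha$ by $x\mapsto\lambda^dx(z/\lambda)$ and $\phi_i\mapsto\lambda^{n_i}\phi_i(z/\lambda)$. All the weights are positive, and $s_D$ has weight $D\cdot\alpha$. The action moves $\tau_1$, so we form
\[
\hat Y=\{(\lambda\cdot\xi,\lambda):\xi\in Y,\ \lambda\in\CC^*\}\subseteq\hat\Af=\Af_\alpha\times\Af^1 .
\]
Put $k=D\cdot\alpha-1$, so that $\hat s=s_D/\lambda^k$ has weight one. Put $\hat\Psi=\Psi_{\hat s}(\hat Y)$. Lemma~\ref{lem:cone} gives $H^i(\hat Y)\cong H^i(\hat\Af-0,\hat\Psi)$ for $i\le q$.

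Let $\iota$ be the inclusion of $\{\lambda=0\}$. The support of $\iota^!\hat\Psi$ consists of points $(\xi,0)$ with $\xi$ a limit section. We claim that $\iota^!\hat\Psi$ vanishes near such a point when $\xi$ is tame.

Apply Proposition~\ref{prop:local} with $\tau_0=(\infty\mapsto y_\infty)$, and with $\Sigma$ consisting of $0$ and the defects of $\xi$. At $0$ we use a variant $\hat\fA$ of the local model. It has $\lambda$ as a further coordinate, and its divisor is $h=(0)+\lambda g_1+\sum w_i$, where $g_1$ is the source of $\tau_1$. The proposition was proved with the divisors held fixed, so it shows that
\[
Q\times\Af^1\longrightarrow\hat\fA\times\prod_{a\in\Sigma-0}\fA_{\nu_a,1}
\]
is smooth at $(\xi,0)$. Near this point, $\hat Y$ is the preimage of $\hat\fY\times\prod\fY_a$. Here $\hat\fY\subseteq\hat\fA$ is the locus, over $\lambda\ne0$, of local solutions to the condition $0\mapsto y$ and to the translate of $\tau_1$ by $\lambda$. Moreover $s_D$ is a unit times the function $s_D^\loc$ defined by the same formula from $\bar x$ and $w^0$.

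Since $\nu_0$ and $\len\tau_1$ are bounded, the data $(\hat\fA,\hat\fY,s_D^\loc,\lambda)$ range over a family of finite type which does not depend on $\alpha$. Lemma~\ref{lem:pole}, applied before dividing by $\cO_h^\times$, gives one $k_0$ for the whole family. Once $D\cdot\alpha>k_0$, the claim follows from smooth pullback and \eqref{eq:kunneth}.

Thus $\iota^!\hat\Psi$ lies in $\pD^{\ge\dim Y}$ and is supported on the closure of the non-tame sections. By Proposition~\ref{prop:tame} and (F2), it has no cohomology sheaves in degrees $\le q+1$. Hence $H^i(\hat Y)\cong H^i(\{\lambda\ne0\},\hat\Psi)$ for $i\le q$. Over $\lambda\ne0$, the action identifies $\hat Y$ with $Y\times\CC^*$ and $\hat s$ with $\lambda s_D$. So this isomorphism is the map in the statement tensored with $H^*(\CC^*)$.
\end{proof}

\section{Gluing maps}\label{sec:gluing}

For a jet condition $\tau$ and a point $c\notin\supp\tau$, put
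\[
P_q(\alpha;\tau)=H_q\bigl(M_{\alpha+H}(\tau),\ \sigma_cM_\alpha(\tau)\bigr).
\]
Up to isomorphism this group does not depend on $c$. Whenever several jet conditions are compared, we use a single $c$ outside all their supports. We write $P_q(\alpha;\tau,y)$ when the condition $0\mapsto y$ is added. In this section $\tau$ is anchored.

\subsection{Attaching a free curve}
Let $\mathcal C\to\Af^1$ be the blowup of $\PP^1\times\Af^1$ at $(z,t)=(0,0)$. Its special fibre is $C\cup C'$, where $C=\PP^1$, and the exceptional curve $C'$ has coordinate $\zeta=z/t$ and meets $C$ at $\zeta=\infty$.

Fix $\beta=(b;\nu)$. Let $\cV_\alpha\to\Af^1$ be the space of separated sections on the fibres of $\mathcal C$ which satisfy $\tau$, and at which the defining equations have independent differentials along the fibre. On the special fibre we require class $\alpha-\beta$ on $C$ and class $\beta$ on $C'$, and we require that $w$ and the zeros of $x$ avoid the node. In coordinates, the coefficient of $z^j$ in $x$ is written as $t^{\max(b-j,0)}$ times a new variable. The same is done for $\phi_i$, with $\nu_i$ in place of $b$.

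The map $\cV_\alpha\to\Af^1$ is smooth, and its fibre over $t\ne0$ is $M_\alpha(\tau)$. There is a \emph{contraction} $\cV_\alpha\to\Af_\alpha$. On the special fibre it takes a section with restriction $(w',x')$ to $C$ to the point $(w'+\nu\cdot0,\,z^bx')$. We define $\cV_\alpha^y$ in the same way, adding the condition that $\zeta=0$ maps to $y$. On $\cV_\alpha^y$ the function $s_D$ is $t^{D\cdot\beta}$ times a unit.

For $y'\notin\Xi$, let $F_\beta(y')$ be the space of free maps $\rho$ of class $\beta$ with $\rho(\infty)=y'$. The special fibre of $\cV_\alpha$ contains $M_{\alpha-\beta}(\tau,y')\times F_\beta(y')$. If $\rho(0)=y\notin\Xi$, then the special fibre of $\cV_\alpha^y$ contains $M_{\alpha-\beta}(\tau,y')\times\{\rho\}$. To check independence of the differentials, first solve the linearized equations on $C'$ using Lemma~\ref{lem:transverse}(2). Then solve them on $C$ with the value at the node prescribed, which is possible by the definition of $M_{\alpha-\beta}(\tau,y')$.

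The part of $\cV_\alpha$ over $[0,\infty)$ is a manifold with boundary. It is therefore homotopy equivalent to its interior $M_\alpha(\tau)\times(0,\infty)$. The same holds for $\cV_\alpha^y$, and everything is compatible with $\sigma_c$. Including the boundary thus gives \emph{gluing maps}
\[
G_\rho:P_q(\alpha-\beta;\tau,y')\to P_q(\alpha;\tau),\qquad
G_\rho^y:P_q(\alpha-\beta;\tau,y')\to P_q(\alpha;\tau,y).
\]
When both are defined, $G_\rho$ is $G^y_\rho$ followed by the map forgetting the condition at $0$. By construction, $G_\rho$ depends only on the connected component of $\rho$ in $F_\beta(y')$.

\begin{lem}\label{lem:compose}
Let $\rho'\in F_{\beta'}(y')$ and $\rho\in F_\beta(y)$, where $y=\rho'(0)\notin\Xi$. Let $\rho''\in F_{\beta'+\beta}(y')$ be a smoothing of the chain $\rho'\cup\rho$. Then $G_\rho\circ G^y_{\rho'}=G_{\rho''}$.
\end{lem}
\begin{proof}
A chain of free curves has unobstructed deformations with one point fixed, so $\rho''$ exists. Repeat the construction of $\cV_\alpha$ for the family of chains over $\Af^2$ with coordinates $z$, $z/t_1$ and $z/(t_1t_2)$. Over $[0,\infty)^2$ we obtain a manifold with corners, which is homotopy equivalent to its interior. Its corner contains $M_{\alpha-\beta-\beta'}(\tau,y')\times\{\rho'\}\times\{\rho\}$.

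We can move this subspace into the interior in two ways. Moving first along the face $t_2=0$, with the last component kept equal to $\rho$, gives $G_\rho\circ G^y_{\rho'}$. Moving first along the face $t_1=0$, by keeping the section on $C$ fixed and smoothing $\rho'\cup\rho$, gives $G_{\rho''}$.
\end{proof}

\subsection{Vanishing of gluing maps}

\begin{prop}\label{prop:kill}
Suppose that $\beta-H$ is ample of degree $\ge3$. If $K^2\le2$, suppose also that $\beta$ is not proportional to $K$. There is a dense open subset $X_\beta\subseteq X-\Xi$, depending only on $\beta$, such that $G_\rho=0$ for all $y'\in X_\beta$ and all $\rho\in F_\beta(y')$.
\end{prop}
\begin{proof}
First let $\rho_0$ be a map of class $H$. The contraction takes $(\xi,\rho_0)$ to $\sigma_0\xi\in M_\alpha(\tau)$, and it is the identity on the fibres with $t\ne0$. Hence $G_{\rho_0}$ is induced by the map of pairs
\[
\sigma_0:\bigl(M_\alpha(\tau),\sigma_cM_{\alpha-H}(\tau)\bigr)\longrightarrow\bigl(M_{\alpha+H}(\tau),\sigma_cM_\alpha(\tau)\bigr).
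\]
A path from $0$ to $c$ avoiding $\supp\tau$ gives a homotopy of maps of pairs from $\sigma_0$ to $\sigma_c$. The image of $\sigma_c$ lies in the subspace, so $G_{\rho_0}=0$.

By Lemma~\ref{lem:compose}, it now suffices to show that for general $y'$ every component of $F_\beta(y')$ contains a smoothing of a chain $\rho'\cup\rho_0$, where $\rho'\in F_{\beta-H}(y')$. Let $\bar F\to\Af^1$ be the space of maps from the fibres of $\mathcal C$ to $X$ that are free on each component and have class $\beta$. On the special fibre we require classes $\beta-H$ and $H$, with the node mapping outside $\Xi$. This space is smooth over $\Af^1$. So it is irreducible, by Theorem~\ref{thm:testa} and the discussion following it.

Evaluation at $\infty$ is a smooth map $\bar F\to X$. The divisor $t=0$ is nonempty by Theorem~\ref{thm:testa}, and it dominates $X$. Since $\bar F$ is irreducible, the components of the geometric generic fibre of $\bar F\to X$ are conjugate, so they all meet this divisor. The same then holds for a general fibre.
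\end{proof}

We call a point $y$ \emph{very general} if it lies in every $X_\beta$ and every rational curve through it is free. This excludes countably many proper closed subsets \cite[II.3.11]{Kollar}. Through a very general point there pass finitely many conics and at most a one-dimensional family of cubics.

\section{Stability for section spaces}\label{sec:stability}

\begin{thm}\label{thm:stability}
Fix $q$ and $m$. For $\delta(\alpha)\gg0$, we have $P_i(\alpha;\tau)=0$ for all $i\le q$ and all jet conditions $\tau$ of length $\le m$.
\end{thm}

We argue by induction on $q$, the case $q=-1$ being empty. \emph{Until the end of the proof, we assume the theorem for $q-1$ and every $m$.}

\subsection{Stratifying by the type at a point}
Let $\tau$ have length $\le m$, with $0\notin\supp\tau$. For $\gamma\in\{\alpha,\alpha+H\}$ we define a space $Z_\gamma$ and a complex $\cK_\gamma$ on it, in two cases.
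\begin{enumerate}
\item[(I)] $Z_\gamma=M_\gamma(\tau)$ and $\cK_\gamma=\Lambda$.
\item[(II)] The condition $\tau$ is anchored, $y\notin\Xi$, and $D$ is a fixed class with $D\cdot\alpha\gg0$. We put $\cK_\gamma=\Psi_{s_D}(M_\gamma(\tau,y))$, and $Z_\gamma$ is its support.
\end{enumerate}
In both cases $Z_\gamma$ has pure dimension $e_\gamma$ and $\cK_\gamma\in\pD^{\ge e_\gamma}$. Here $e_\gamma=|\gamma|+2-2\len\tau$ in case (I), and it is three less in case (II). The embedding $\sigma_c$ induces a map $R\Gamma(Z_{\alpha+H},\cK_{\alpha+H})\to R\Gamma(Z_\alpha,\cK_\alpha)$. Let $\mathbf P^*$ be its \emph{relative cohomology}, that is, the cohomology of its homotopy fibre. In case (I), $\mathbf P^q$ is dual to $P_q(\alpha;\tau)$. In case (II) it is dual to $P_q(\alpha;\tau,y)$, by Theorem~\ref{thm:lefschetz}.

Call a type $\theta=(b;\nu)$ at $0$ \emph{bounded} if $b$ and all $\nu_i$ are at most $B$. Put $k=2B+2$. Let $J_\theta$ be the variety of jets at $0$ of maps to $\PP(V)$, of length $k+\sum\nu_i-b\ge B+2$. The union
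\[
U_{\gamma,\theta}=\bigcup_{j\in J_\theta}M_{\gamma-\theta}(\tau\cup j)
\]
is open in $M_{\gamma-\theta}(\tau)$, and the map $\mathrm{ev}:U_{\gamma,\theta}\to J_\theta$ is smooth. By undoing the reduction at $0$, we regard $U_{\gamma,\theta}$ as a set of points of $A_\gamma$ having type $\theta$ at $0$.

On $\fA_{\nu,k}$ we have local versions $(\fZ,\cK^\loc)$ of $(Z_\gamma,\cK_\gamma)$. In case (I) they are $\fY_0$ and its constant sheaf. In case (II) they are $\Psi_{s_D^\loc}(\fY_0)$ and its support. This makes sense on the stack, because $\cO_h^\times$ multiplies $s_D^\loc$ by units. By Proposition~\ref{prop:local} with $\Sigma=\{0\}$, and by \eqref{eq:preimage}, the pair $(Z_\gamma,\cK_\gamma)$ is the smooth pullback of $(\fZ,\cK^\loc)$ near $U_{\gamma,\theta}$. These identifications are compatible with $\sigma_c$, which multiplies $\bar x$ by a unit.

The locus of type $\theta$ in $\fA_{\nu,k}$ has $J_\theta$ as its space of orbits, and its stabilizers are connected and unipotent. So we may identify constructible complexes on it with complexes on $J_\theta$. Stratify the part of $J_\theta$ that lies in $\fZ$ by smooth connected subvarieties $L$ such that:
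\begin{itemize}
\item the $!$-restriction $\mathcal F_L$ of $\cK^\loc$ to $L$ has locally constant cohomology sheaves;
\item for both values of $\gamma$, the map $\mathrm{ev}$ is a topological fibre bundle over $L$, which can be arranged by \cite[Corollaire 5.1]{Verdier};
\item $L$ is either open or nowhere dense in $\fZ$.
\end{itemize}
Call $L$ \emph{principal} if it is open in $\fZ$. The complex $\mathcal F_L$ lies in degrees $\ge0$. By (F2), it lies in degrees $\ge1$ unless $L$ is principal. For $j\in L$ write $Z_\gamma^j=M_{\gamma-\theta}(\tau\cup j)\subseteq Z_\gamma$.

\begin{prop}\label{prop:detect}
Let $\delta(\alpha)\gg0$, and choose a point $j$ in each principal stratum of each bounded type. Then restriction gives an injection
\[
\mathbf P^q\hookrightarrow\bigoplus_jH^q\bigl(Z^j_{\alpha+H},Z^j_\alpha;\cK\bigr)=\bigoplus_jH^q\bigl(Z^j_{\alpha+H},Z^j_\alpha;\mathcal H^0\cK\bigr).
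\]
\end{prop}
\begin{proof}
Let $Z_{\gamma,L}\subseteq Z_\gamma$ be the set of points of type $\theta$ whose reduction at $0$ has its jet in $L$. It is open when $L$ is principal. List these open pieces first. Then list the other $Z_{\gamma,L}$ in order of increasing type, and within each type in order of decreasing dimension. End with the closed set of points whose type is not bounded. The partial unions are open, and $\sigma_c$ preserves the pieces. So $\mathbf P^*$ is built, through long exact sequences, from the relative cohomology of the pieces with coefficients in the $!$-restrictions of $\cK$.

The last piece has no tame points. By Proposition~\ref{prop:tame} and (F2), it contributes nothing in degrees $\le q$.

Let $\mathcal G$ be the $!$-restriction of $\cK_\gamma$ to $Z_{\gamma,L}$, and let $\iota:\mathrm{ev}^{-1}(L)\to Z_{\gamma,L}$ be the open inclusion. We claim that $\mathcal G\to R\iota_*\iota^*\mathcal G$ is an isomorphism near every tame point $\xi$. Apply Proposition~\ref{prop:local}, with $\Sigma$ consisting of $0$, the support of $\tau$ and the defects of $\xi$. Let $j'$ be the inclusion of $\fY'=\prod_{a\ne0}\fY_a$ in the corresponding product of local models. By \eqref{eq:preimage} and \eqref{eq:kunneth}, near $\xi$ the complex $\mathcal G$ is the smooth pullback of $\mathcal F_L\boxtimes Rj'_*\Lambda$. Also $\mathrm{ev}^{-1}(L)$ is the preimage of $L\times\fY'$; the required independence of differentials follows by restricting the smooth map to the locus of type $\theta$. This proves the claim.

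The $!$-restriction of $\mathcal G$ to the complement of $\mathrm{ev}^{-1}(L)$ is therefore supported on the closure of the non-tame points, and it lies in $\pD^{\ge e_\gamma}$. By (F2), we may replace $Z_{\gamma,L}$ by $\mathrm{ev}^{-1}(L)$ in degrees $\le q$. The contribution of $L$ is then
\[
H^*(L,\mathcal P_L\otimes\mathcal F_L),
\]
where $\mathcal P_L$ has locally constant cohomology sheaves, with stalk at $j$ dual to $P_*(\alpha-\theta;\tau\cup j)$. Both $\theta$ and the length of $j$ are bounded. So the inductive hypothesis shows that $\mathcal P_L$ lies in degrees $\ge q$.

Hence a non-principal stratum contributes only in degrees $\ge q+1$, and $\mathbf P^q$ injects into the sum of the contributions of the principal strata. In degree $q$, a principal stratum contributes $H^0(L,\mathcal H^q\mathcal P_L\otimes\mathcal H^0\mathcal F_L)$. This injects into the stalk at $j$, which is the group in the statement.
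\end{proof}

\begin{cor}\label{cor:bend}
For $\delta(\alpha)\gg0$ there is a very general point $y$ such that $P_q(\alpha;\tau,y)\to P_q(\alpha;\tau)$ is surjective.
\end{cor}
\begin{proof}
In case (I) the stack $\fZ=\fY_0$ is irreducible, and the locus of type $\theta$ is nowhere dense in it unless $\theta=0$. So the only principal stratum is a dense open subset of $J_0$. Choose $j$ in it with $y=j(0)$ very general. By Proposition~\ref{prop:detect}, $P_q(\alpha;\tau\cup j)\to P_q(\alpha;\tau)$ is surjective. This map factors through $P_q(\alpha;\tau,y)$.
\end{proof}

\subsection{Homological bend-and-break}
We now identify the principal strata in case (II).

\begin{lem}\label{lem:principal}
In case (II), suppose that $y$ is very general. Let $L\subseteq J_\theta$ be a principal stratum such that $\mathrm{ev}^{-1}(L)$ is nonempty for one of the two values of $\gamma$. Then one of the following holds.
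\begin{enumerate}
\item $|\theta|=3$, and $L$ is open in $J_\theta$.
\item $|\theta|=2$, and $L$ is open in the space of jets centred on the image of a conic through $y$.
\end{enumerate}
\end{lem}
\begin{proof}
The set $\mathrm{ev}^{-1}(L)$ is open in $Z_\gamma$, so it has dimension $e_\gamma$. Comparing with $\dim U_{\gamma,\theta}$ gives $\operatorname{codim}L=3-|\theta|$. A general point $\xi$ of $\mathrm{ev}^{-1}(L)$ is tame. Let $\beta$ be its defect at $0$, and let $\mu\le B$ be the order of contact of $f$ with $\bigcup E_i$ at $0$. Then $|\beta|=|\theta|+\mu$.

If $\beta=0$, then $x(0)$ is a nonzero multiple of $v$ and $0\notin w$. So $s_D$ is a unit near $\xi$, which contradicts $\xi\in Z_\gamma$. Hence Lemma~\ref{lem:bubble} gives a connected cycle of class $\beta$, with rational components, through $f(0)$ and $y$. Thus $|\beta|\ge2$, and if $|\beta|=2$ then $f(0)$ lies on one of the finitely many conics through $y$.

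Jets with contact order $\mu$ have codimension $2\mu$ in $J_\theta$. They determine $f(0)$, and requiring $f(0)$ to lie on a given conic is one further condition. Put $\epsilon=1$ if $|\beta|=2$ and $\epsilon=0$ otherwise. Then
\[
3-|\beta|+\mu=\operatorname{codim}L\ge2\mu+\epsilon .
\]
Since $|\beta|+\epsilon\ge3$, we get $\mu=0$ and $|\beta|+\epsilon=3$. So $\theta=\beta$ and $\operatorname{codim}L=\epsilon$.
\end{proof}

\begin{prop}\label{prop:break}
Fix $m$ and $D$. Let $\tau$ be anchored of length $\le m$, and let $y$ be very general. For $\delta(\alpha)\gg0$ and $D\cdot\alpha\gg0$, the group $P_q(\alpha;\tau,y)$ is spanned by the images of the maps
\[
G^y_\rho:P_q(\alpha-\beta;\tau,y')\longrightarrow P_q(\alpha;\tau,y),
\]
where $y'$ is very general, $\rho\in F_\beta(y')$, $\rho(0)=y$, $|\beta|\le3$ and $D\cdot\beta>0$.
\end{prop}
\begin{proof}
Let $L$ be a principal stratum that contributes in Proposition~\ref{prop:detect}, and write $\beta$ for its type. By Lemma~\ref{lem:principal} we may choose $j\in L$ so that $y'=j(0)$ is very general and different from $y$. (A conic through a very general point contains uncountably many of them.) If $|\beta|=3$, we also arrange that $y'$ lies on no conic through $y$, and on only finitely many cubics through $y$. With this choice,
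\begin{enumerate}
\item[($*$)] every connected effective cycle of degree $\le|\beta|$, with rational components and containing $y$ and $y'$, is reduced and irreducible of degree $|\beta|$.
\end{enumerate}
Up to rescaling the source, there are finitely many maps $\rho$ of class $\beta$ with $\rho(\infty)=y'$ and $\rho(0)=y$. All of them are free. Let $\mathcal R$ be a set of representatives.

Let $\xi_n\in M_\gamma(\tau,y)$ converge to $\xi\in Z^j_\gamma$, and let $\xi'$ be the reduction of $\xi$ at $0$. We claim that, after passing to a subsequence, there are $t_n\to0$ and $\rho\in\mathcal R$ such that $(\xi_n,t_n)$ converges to $(\xi',\rho)$ in $\cV_\gamma^y$.

Indeed, the graphs of the maps $f_n=f_{\xi_n}$, marked at $0$, subconverge to a stable map to $\PP^1\times X$. Its tree over $0$ joins $y'$ to $y$. As in Lemma~\ref{lem:bubble}, the class of the tree is $\beta$ minus the sum of those defects of $\xi_n$ that tend to $0$. By ($*$) there are no such defects, and the tree has exactly one noncontracted component. Since $y\ne y'$, stability leaves no room for contracted components. So $f_n(t_n\zeta)\to\rho(\zeta)$ for suitable $t_n$ and $\rho\in\mathcal R$. Now write $x$ in a general basis of $V$. The zeros near $0$ of its three coordinates, and those of the $\phi_i$, are $t_n$ times sequences converging to the corresponding zeros for $\rho$. This is convergence in the coordinates of $\cV_\gamma^y$, and the claim is proved.

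Since $\xi\in Z_\gamma$, the function $s_D$ tends to $0$ along some such sequence. Hence $D\cdot\beta>0$, and $s_D$ tends to $0$ along every such sequence.

For $\rho\in\mathcal R$, take a small ball around $(\xi',\rho)$ in the manifold $\cV^y_\gamma$, and remove the divisor $t=0$. The image of what remains is a connected open subset of $M_\gamma(\tau,y)$. For distinct $\rho$ these images are disjoint, because the space of stable maps is Hausdorff. By the claim, as the balls shrink, the unions of these images are cofinal among the traces on $M_\gamma(\tau,y)$ of neighbourhoods of $\xi$. So the stalk of $\mathcal H^0\cK_\gamma$ at $\xi$ is $\Lambda^{\mathcal R}$.

Finally, the contraction and $s_D$ map the part of $\cV^y_\gamma$ over $[0,\infty)$ to $\Af_\gamma\times\Af^1$. The interior goes to the graph of $s_D$. Pulling back, and restricting to the subspace $Z^j_\gamma\times\{\rho\}$ of the boundary, gives a morphism $\cK_\gamma|_{Z^j_\gamma}\to\Lambda$ that is compatible with $\sigma_c$. By the definition of the gluing map, the composite
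\[
\mathbf P^q\longrightarrow H^q(Z^j_{\alpha+H},Z^j_\alpha;\cK)\longrightarrow H^q(Z^j_{\alpha+H},Z^j_\alpha;\Lambda)
\]
is dual to $P_q(\alpha-\beta;\tau\cup j)\to P_q(\alpha-\beta;\tau,y')\to P_q(\alpha;\tau,y)$, the second map being $G^y_\rho$. By the previous paragraph, these morphisms together identify $\mathcal H^0\cK_\gamma|_{Z^j_\gamma}$ with $\Lambda^{\mathcal R}$. So Proposition~\ref{prop:detect} says that the duals of the maps $G_\rho^y$ are jointly injective.
\end{proof}

\subsection{Completion of the induction}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Choose the coordinate so that $0,\infty\notin\supp\tau$. Corollary~\ref{cor:bend}, applied at the point $\infty$, lets us add a condition $\infty\mapsto y_\infty$. So we may assume that $\tau$ is anchored. Applied at $0$, it gives a very general $y$ such that $P_q(\alpha;\tau,y)$ surjects onto $P_q(\alpha;\tau)$.

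Let $D_1,\dots,D_l$ be a sequence in which each $E\in\mathcal E$ occurs $H\cdot E+3$ times. Apply Proposition~\ref{prop:break} with $D_1$, then apply it with $D_2$ to each of the resulting groups, and so on. This is allowed for $\delta(\alpha)\gg0$, because each step changes $\alpha$ by an effective class of degree at most $3$, and $D_i\cdot\alpha\ge\delta(\alpha)$. By Lemma~\ref{lem:compose}, the group $P_q(\alpha;\tau)$ is spanned by the images of maps $G_\rho$ with $y'$ very general, $\rho\in F_\beta(y')$ and
\[
\beta=\beta_1+\dots+\beta_l,\qquad D_i\cdot\beta_i>0 .
\]
Each $\beta_i$ is nef, being the class of a free curve. Hence $(\beta-H)\cdot E\ge3$ for all $E\in\mathcal E$, and $\beta-H$ is ample of degree at least $3$.

Suppose that $K^2\le2$ and $\beta$ is proportional to $K$. Fix a basis of the lattice $K^\perp$. Since $\|\alpha\|_\perp$ is large, some basis vector or its negative, say $D$, has $D\cdot(\alpha-\beta)=D\cdot\alpha\gg0$. We apply Proposition~\ref{prop:break} once more, with this $D$. This replaces $\beta$ by classes $\beta+\beta'$ with $\beta'$ nef and $D\cdot(\beta+\beta')>0$. None of these is proportional to $K$.

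Now all the maps $G_\rho$ vanish by Proposition~\ref{prop:kill}, so $P_q(\alpha;\tau)=0$.
\end{proof}

Put $\delta^+(\alpha)=\inf_{k\ge0}\delta(\alpha+kH)$. Suppose that $\infty\in\supp\tau$, and normalize $x$ by fixing the vector $x(\infty)$. Let $W_\alpha(\tau)$ be the space whose points consist of a tuple $w$ of disjoint divisors of degrees $n_i$ avoiding $\supp\tau$, together with a nonzero vector on the line $\tau(a)$ for each finite $a\in\supp\tau$. Recording $w$ and the vectors $x(a)$ defines a map $M_\alpha(\tau)\to W_\alpha(\tau)$.

\begin{cor}\label{cor:config}
Fix $q$ and $m$. For $\len\tau\le m$ and $\delta^+(\alpha)\gg0$, the map $M_\alpha(\tau)\to W_\alpha(\tau)$ is homology $q$-connected.
\end{cor}
\begin{proof}
The map $\sigma_c$ covers an automorphism of $W_\alpha(\tau)=W_{\alpha+H}(\tau)$. By Theorem~\ref{thm:stability} we may therefore replace $\alpha$ by $\alpha+kH$, with $k$ as large as we wish. Then all the linear conditions on $x$ are independent. So $M_{\alpha+kH}(\tau)$ is obtained from a bundle of affine spaces over $W_\alpha(\tau)$ by removing the locus where $[x]$ has image in $\pi(\Xi)$. The codimension of this locus tends to infinity with $k$, as one sees by evaluating $x$ at many further points.
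\end{proof}

\section{Comparing algebraic and continuous maps}\label{sec:compare}

The image of $\sigma_c$ consists of sections with a defect, so $\sigma_c$ does not act on spaces of maps. We connect the classes $\alpha-H$ and $\alpha$ by a family instead.

\subsection{Removing the defects}
Let $y_0=[v_0]$ and $y_1=[v_1]$ be distinct points such that the line through them contains no $p_i$. Put $u=1/z$, and near $\infty$ regard $x$ as a polynomial in $u$. Let $\tau$ be a jet condition supported in $\Af^1$. We consider two families $\cS_\alpha(\tau)\to T$, each over an affine space.
\begin{enumerate}
\item[(a)] $T\cong\Af^2$ is the space of jets of length two centred at $y_0$. The total space is $S_\alpha(\tau\cup(\infty\mapsto y_0))$, and the map records the jet at $\infty$.
\item[(b)] $T=\Af^1$, with coordinate $\epsilon$. The total space consists of the tuples $(w,x,\kappa,\epsilon)$ such that $(w,[x])\in S_\alpha(\tau)$, the divisors $w$ avoid $\infty$, $\kappa\in\CC$, and
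\[
x\equiv(1+\kappa u)(\epsilon v_0+uv_1)\pmod{u^2}.
\]
The fibres with $\epsilon\ne0$ are fibres of family (a). The fibre with $\epsilon=0$ is $S_{\alpha-H}(\tau\cup(\infty\mapsto y_1))\times\Af^1$.
\end{enumerate}
A superscript $\reg$ denotes the open subset where the equations have independent differentials along the fibre. It is smooth over $T$, and its fibres are the corresponding spaces $M$.

Call $\tau$ \emph{sharp} if none of its jets is the constant jet at one of the $p_i$. Let $\cA_\alpha(\tau)\subseteq\cS_\alpha(\tau)$ be the set of points having no defect in $\Af^1-\supp\tau$. For sharp $\tau$ this set is open. Indeed, a point $a$ carries no defect exactly when $x$ and all the quotients $(x\bmod\ell_i)/\phi_i$ are nonzero at $a$. Defects cannot approach $\supp\tau$, because $\tau$ fixes the orders of vanishing of these polynomials there. They cannot approach $\infty$, because for small $u\ne0$ the vector $x(u)$ is nonzero and $[x(u)]$ is close to the line $y_0y_1$, locally uniformly on $\cS_\alpha(\tau)$.

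\begin{prop}\label{prop:sieve}
Fix $q$ and $m$, and let $\tau$ be sharp of length $\le m$. For $\delta^+(\alpha)\gg0$, in either family and for every $t\in T$, the inclusion of the fibre $\cA_\alpha(\tau)^\reg_t\to\cA_\alpha(\tau)^\reg$ is homology $q$-connected.
\end{prop}
\begin{proof}
Let $\mathcal L$ be the derived pushforward of $\Lambda$ from $T-t$ to $T$. For a variety $p:Y\to T$ put $h^i(Y)=H^i_c(Y,p^*\mathcal L)$. These groups have the usual long exact sequences for closed subsets, and they vanish for $i>2\dim Y+2\dim T$. If $Y$ is smooth over $T$ and has dimension $e$, then $h^{2e-i}(Y)=H_i(Y,Y_t)$ by Verdier duality.

Write $\cS$ and $\cA$ for our two spaces, and $e$ for their expected dimension. By Proposition~\ref{prop:tame}, subvarieties consisting of non-tame points of the fibres do not affect $h^i$ for $i\ge2e-q-1$. This applies in particular to the non-regular points. So we must show that
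\[
h^i(\cA)=0\quad\text{for }i\ge2e-q .
\]
We use induction on $q$, for all $m$ at once. The case $q=-1$ is clear.

The corresponding statement holds for $\cS$. Indeed, by Corollary~\ref{cor:config} and (F4), the map $\cS^\reg\to W_\alpha(\tau\cup(\infty\mapsto y_0))\times T$ is homology $(q+1)$-connected, both on each fibre and on the total space, and $T$ is contractible. It remains to prove that $h^i(\cS-\cA)=0$ for $i\ge2e-q-1$.

Stratify $\cS-\cA$ by the multiset of the triples $(b_a,\nu_a,\mu_a)$ at the defects $a\in\Af^1-\supp\tau$. By semicontinuity the strata are locally closed, and they can be ordered so that their partial unions are closed. We need only consider strata that contain tame points, so the multiset is bounded. At each defect, $\nu_a$ and $\mu_a$ have at most one nonzero entry. Let $\bar\nu_a$ and $\bar\mu_a$ be the sums of their entries.

Map a stratum to the variety $J$ recording the positions of the defects and, at each of them, the jet of $\pi\circ f$ of length $\bar\mu_a+1$. These jets are sharp, and each defect contributes $3$ to $\dim J$. Reduction at the defects identifies the fibre over $j\in J$ with $\cA_{\alpha'}(\tau\cup j)$, where $\alpha'=\alpha-\sum\theta_a$. If $e'$ is its expected dimension, then
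\[
e-e'-\dim J=\sum_a\bigl(3b_a-\bar\nu_a+2\bar\mu_a-1\bigr).
\]
Every summand is at least $1$. If $b_a\ge1$, this follows from $\bar\nu_a\le b_a+\bar\mu_a$. If $b_a=0$, it follows from $0\le\bar\nu_a<\bar\mu_a$.

By induction, the fibres have $h^i=0$ for $i\ge2e'-q+1$. By the Leray spectral sequence with compact supports, the stratum has $h^i=0$ for $i\ge2e'+2\dim J-q+1$. This includes all $i\ge2e-q-1$.
\end{proof}

\subsection{Stabilization of mapping spaces}
Write $\iota_{\alpha,y}:\Alg_{\alpha,y}\to\Top_{\alpha,y}$ for the inclusion of the algebraic maps in the continuous maps of class $\alpha$ sending $\infty$ to $y$.

\begin{prop}\label{prop:step}
Fix $q$. For $\delta^+(\alpha)\gg0$, the map $\iota_{\alpha-H,y_1}$ is an isomorphism on homology in degrees $\le q$ if and only if $\iota_{\alpha,y_0}$ is.
\end{prop}
\begin{proof}
Take $\tau$ empty. Write $\cA^{(a)}$ and $\cA^{(b)}$ for the regular parts of $\cA_\alpha(\emptyset)$ in the two families. There are maps
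\[
\Alg_{\alpha-H,y_1}\longleftarrow\cA^{(b)}_0\longrightarrow\cA^{(b)}\longleftarrow\cA^{(b)}_1\longrightarrow\cA^{(a)}\longrightarrow\Alg_{\alpha,y_0}.
\]
The middle three are isomorphisms on homology in degrees $\le q$, by Proposition~\ref{prop:sieve}. Up to a factor $\Af^1$, the outer two are open inclusions whose complements have no tame points. The spaces $\Alg$ are locally cut out by the expected number of equations. By (F1) and (F2), the outer maps are therefore isomorphisms in these degrees too.

It now suffices to construct a continuous map $\Phi:\cA^{(b)}\to\Top_{\alpha,y_0}$ with two properties. On the fibre $\epsilon=1$ it should be the inclusion. On the fibre $\epsilon=0$ it should be homotopic to the map to $\Top_{\alpha-H,y_1}$ followed by a homotopy equivalence.

Choose $\eta_0>0$ such that $av_0+uv_1+v'$ lies outside $\bigcup\ell_i$ whenever $(a,u)\ne(0,0)$ and $\|v'\|\le\eta_0|u|$. On $\cA^{(b)}$ we have $x(u)=\epsilon(1+\kappa u)v_0+uv_1+O(u^2)$. Choose a continuous function $\eta>0$ on $\cA^{(b)}$ such that the remainder has norm at most $\eta_0|u|$ for $|u|\le\eta$. On this disc replace $x$ by
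\[
x(u)+(1-\epsilon)(1-|u|/\eta)\,v_0 .
\]
This vector avoids $\bigcup\ell_i$, agrees with $x$ on the boundary, and equals $v_0$ at $u=0$. Together with $f$ outside the disc, it defines a continuous map to $X$ of class $\alpha$. Let $\Phi$ assign this map to the given point.

For $\epsilon=1$ nothing has changed. For $\epsilon=0$, up to homotopy, $\Phi$ makes $f$ constant near $\infty$ and then inserts a fixed map of a disc, sending the boundary to $y_1$ and the centre to $y_0$. This operation is a change of base point followed by a translation in the double loop space. So it is a homotopy equivalence $\Top_{\alpha-H,y_1}\to\Top_{\alpha,y_0}$.
\end{proof}

\subsection{Proof of the main theorem and its corollary}\label{sec:final}
We use the following result of Das and Tosteson. It combines \cite[Theorem 1.1]{DT} with the comparison of positive and continuous maps made in the proof of \cite[Corollary 1.2]{DT}, which relies on \cite{BHM}.

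\begin{thm}[\cite{DT}]\label{thm:DT}
Fix $q$ and a base point $y\notin\bigcup E_i$, and let $\alpha=(d;n)$. If $d-\sum n_i$ and all the $n_i$ are sufficiently large in terms of $q$, then $\iota_{\alpha,y}$ is an isomorphism on integral homology in degrees $\le q$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first arrange that $\delta^+(\alpha)=\delta(\alpha)$. Since $H$ is nef, this is automatic when $K^2\ge3$. When $K^2\le2$, the Geiser or Bertini involution acts by $-1$ on $K^\perp$. After composing $\pi$ with it if necessary, the projections of $\alpha$ and $H$ to $K^\perp$ make an angle of at most $90^\circ$. Then $\|\alpha+kH\|_\perp\ge\|\alpha\|_\perp$ for all $k\ge0$. Only two blowdowns are involved, so our thresholds remain uniform in $\alpha$.

Let $y_1$ be the base point, and choose $y_0$ so that the line $y_0y_1$ contains no $p_i$. Apply Proposition~\ref{prop:step} repeatedly, exchanging $y_0$ and $y_1$ at each step. For $\delta(\alpha)\gg0$ and every $k\ge0$, it shows that $\iota_{\alpha,y_1}$ is an isomorphism on $\Lambda$-homology in degrees $\le q+2$ if $\iota_{\alpha+2kH,y_1}$ is. Since $n_i\ge\delta(\alpha)$, the latter holds for large $k$ by Theorem~\ref{thm:DT}.

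The threshold does not depend on the field $\Lambda$. By the universal coefficient theorem, the integral relative homology of $\iota_{\alpha,y_1}$ vanishes in degrees $\le q+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If (2) holds, then $\delta(k\alpha)=k\delta(\alpha)$ tends to infinity, and (1) follows from Theorem~\ref{thm:main}.

Suppose instead that $K^2\le2$ and that $\alpha$ is proportional to $K$. Put $\gamma=-K$ if $K^2=2$, and $\gamma=-2K$ if $K^2=1$. The surface $X$ is covered by conics of class $\gamma$. In degree $2$ they are the preimages of the tangent lines to the branch quartic. In degree $1$ they are the preimages of the plane sections of the quadric cone that are bitangent to the branch curve. So the base point is a smooth point of a free conic $R$ of class $\gamma$.

For $k\ge2$, the pointed maps of class $k\gamma$ with image $R$ form a closed subvariety of $\Alg_{k\gamma,*}(\PP^1,X)$ of dimension $2k$. These maps are free, so $\Alg_{k\gamma,*}(\PP^1,X)$ is smooth of dimension $2k$ along this subvariety. It is therefore a connected component. By Theorem~\ref{thm:testa}, there are also maps of class $k\gamma$ through the base point that are birational onto their image. Hence $\Alg_{k\gamma,*}(\PP^1,X)$ is disconnected. On the other hand $\Top_{k\gamma,*}(\PP^1,X)$ is connected, since $X$ is simply connected. So (1) fails for $i=0$.
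\end{proof}

\end{document}
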